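\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Drop}{\textnormal{\textsf{Drop}}}
\newcommand{\Restore}{\textnormal{\textsf{Restore}}}
\newcommand{\Reveal}{\textnormal{\textsf{Reveal}}}
\newcommand{\Release}{\textnormal{\textsf{Release}}}
\newcommand{\Draw}{\textnormal{\textsf{Draw}}}
\newcommand{\Insert}{\textnormal{\textsf{Insert}}}

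\title{An optimal sampling local lemma for permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A formula of \emph{permutations with disjunctive constraints} (PDC) asks for one or more permutations that avoid a list of forbidden partial assignments. Let $p$ be the largest violation probability, $\Delta$ the constraint degree and $k$ the width. He, Qiu and Sun gave an approximate sampler for the case where $pk^{518}\Delta^{786}$ is small and all permutations are large.

We give an exact sampler that works whenever $10^4p\Delta^2\le 1$, for all widths and all permutation sizes. On $n$ variables and $m$ constraints it takes expected time $O(n+km)$. We also obtain an approximate counting algorithm. Unless $\mathbf{NP}=\mathbf{RP}$, only the constant in the condition can be improved.

In fact $\Delta$ can be replaced by the largest number of constraints that involve one variable or one value. This strengthens the known results even for independent variables: it covers all $k$-CNF formulas with at most $2^{k/2}/100$ occurrences per variable, within a constant factor of the hardness bound. For width two we prove a stronger theorem, which gives exact samplers for Latin transversals, for Latin rectangles with linearly many rows, and for permutations with linearly many forbidden positions per line.
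\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Many combinatorial objects are permutations, or tuples of permutations, that avoid a list of local patterns. Three standard examples are:
\begin{itemize}
\item \textbf{permutations with restricted positions}, which are counted by the permanent of a 0-1 matrix;
\item \textbf{Latin transversals}, which select cells with distinct symbols from a square array;
\item \textbf{Latin rectangles}, whose rows are permutations that disagree in every position.
\end{itemize}
The lopsided Lov\'asz Local Lemma (LLL) shows that such objects exist when the patterns are sparse \cite{ES91,LS07}, and the algorithm of Harris and Srinivasan finds one \cite{HS17}. We study the problem of generating one uniformly at random.

We use the model of He, Qiu and Sun \cite{HQS24}. A \emph{PDC formula} $\Phi=(\mathcal P,\mathcal Q,\cC)$ consists of disjoint variable sets $P_1,P_2,\dots$, disjoint value sets $Q_1,Q_2,\dots$ with $|P_i|=|Q_i|=q_i$, and a set $\cC$ of constraints. We call variables \emph{rows} and values \emph{columns}. A \emph{line} is a row or a column, and a \emph{cell} is a pair $(x,y)\in P_i\times Q_i$. A \emph{valid} assignment $X$ chooses a bijection $P_i\to Q_i$ for every $i$, and we view it as a set of cells.

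A constraint has the form $(x_1\ne y_1)\lor\dots\lor(x_j\neq y_j)$ with $j\ge1$. We identify it with the set $C$ of its cells $(x_1,y_1),\dots,(x_j,y_j)$, so that $X$ violates $C$ exactly when $C\subseteq X$. A constraint with two cells in one line is never violated, and we assume that there is none. A \emph{solution} is a valid assignment that violates no constraint.

Let $\Phi$ have $n$ variables and $m\ge1$ constraints, and let $\PP$ be the uniform distribution on valid assignments. The relevant parameters are:
\begin{itemize}
\item the \emph{width} $k=\max_C|C|$ and the \emph{minimum size} $q=\min_i q_i$;
\item the \emph{violation probability} $p=\max_C p_C$, where $p_C=\PP[C\subseteq X]$;
\item the \emph{constraint degree} $\Delta$, the largest number of constraints that share a line with a given constraint, itself included;
\item the \emph{line degree} $d$, the largest number of constraints that meet a given line.
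\end{itemize}
We have $d\le\Delta\le 2kd$ and $m\le nd$. The formula is \emph{$(k,q)$-uniform} if all constraints have $k$ cells and all permutations have size $q$.

\subsection{Sampling LLL}
Sampling under local lemma conditions began with \cite{GJL19,Moi19} and has mostly been studied for independent variables. Write $D$ for the dependency degree in that setting. The problem is hard once $pD^2$ exceeds a constant \cite{BGGGS19}. Wang and Yin \cite{WY24} approached the exponent $2$ for atomic constraints over large domains. Liu, Wang, Yin, Zhang and Zhou \cite{LWYZZ26} reached it, giving counting algorithms and a near-linear time exact sampler under $4\e p(D+1)^2\le1$. Concurrently with that sampler, Achlioptas \cite{Ach26} and Jain, Mizgerd and Pham \cite{JMP26} gave approximate samplers and asymmetric criteria.

All these results need a product space. One may treat a whole permutation as a single variable, but the dependency degree can then be of order $kd\max_iq_i$. For a single permutation, all constraints become dependent.

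The only sampling local lemma for permutations that we know of is that of \cite{HQS24}. It assumes that $q$ exceeds a large constant and samples within total variation distance $\varepsilon$ in two regimes, where $c$ is a constant:
\begin{itemize}
\item for general formulas with $cpk^{518}\Delta^{786}\le1$, in time $\widetilde O(k\Delta n^7/\varepsilon^2)$;
\item for $(k,q)$-uniform formulas with $k\ge24$ and $q^k\ge ck^{24}\Delta^{32}$, in time $\widetilde O(k\Delta^2n^{1.001}/\varepsilon)$.
\end{itemize}
This leaves open whether permutations obey the same threshold $p\Delta^2\asymp1$ as independent variables, and whether large permutations must slow the sampler down.

\subsection{Main results}
We answer both questions. To \emph{count approximately} means to output, with probability at least $3/4$, the number of solutions up to a factor $1\pm\varepsilon$, for a given $\varepsilon\in(0,1)$.

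\subsection*{Results on general formulas}
\begin{theorem}\label{thm:main}
Every PDC formula with
\[
10^4\,p\,d^2\le 1,
\]
and in particular every PDC formula with $10^4p\Delta^2\le1$, is satisfiable. For such formulas one can output an exactly uniform solution in expected time $O(n+km)$, and count approximately in expected time $O(km+kn^2/\varepsilon^2)$.
\end{theorem}

The implied constants are absolute. When all constraints have the same width, the sampling time is linear in the length of the formula. The condition is optimal up to its constant, for every permutation size and every even width.

\begin{proposition}\label{prop:hard}
Fix $q\ge2$ and an even $k\ge2$. Unless $\mathbf{NP}=\mathbf{RP}$, there is neither an FPRAS nor a polynomial-time approximate sampler for $(k,q)$-uniform formulas with $p=q^{-k}$, $d\le4q^{k/2}$ and $\Delta\le 8q^{k/2}$. These formulas have $pd^2\le16$ and $p\Delta^2\le64$.
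\end{proposition}

This is the reduction of \cite{BGGGS19} transcribed to permutations; see Appendix~\ref{app:hard}.

\subsection*{Results on width two}
For constraints with at most two cells, it suffices to bound the conflicts of each cell instead of each line.

\begin{theorem}\label{thm:two}
Let $k\le2$ and $b\ge1$. Suppose that every cell lies in at most $b$ constraints of width two, that every line meets at most $b$ constraints of width one, and that
\[
q\ge500\,b .
\]
Then the formula is satisfiable. One can output an exactly uniform solution in expected time $O(nd)$, and count approximately in expected time $O(n^2d/\varepsilon^2)$.
\end{theorem}

By the case $k=2$ of Proposition~\ref{prop:hard}, the problem is hard for $b=4q$. We have not optimized the constants, and $10^4$ is much larger than the constant $4\e$ of \cite{LWYZZ26}. We do not know whether, for $(k,q)$-uniform formulas with $k\ge3$, it suffices that every cell lie in at most a small constant times $q^{k/2}$ constraints.

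\subsection{Applications}
\textbf{Satisfiability.} Theorem~\ref{thm:main} covers $k$-CNF formulas in which every variable occurs at most $d\le2^{k/2}/100$ times. In terms of $d$, the condition of \cite{LWYZZ26} allows $d$ of order $2^{k/2}/k$, while the problem is hard for $d\ge5\cdot2^{k/2}$ \cite{BGGGS19}. To our knowledge, the order $2^{k/2}$ had been reached only for monotone formulas, by Hermon, Sly and Zhang \cite{HSZ19}.

\textbf{Restricted positions.} The permanent of any 0-1 matrix can be approximated in polynomial time \cite{JSV04}, now in time $\widetilde O(q^3)$ for a matrix of order $q$ \cite{CGVY26}. Building on Huber's algorithm \cite{Hub06}, the paper \cite{HQS24} samples exactly in time $O(q^2)$ when each line has at most $\sqrt{(q-2)/20}$ zeros. Theorem~\ref{thm:two} achieves this time with up to $q/500$ zeros per line.

\textbf{Latin structures.} We obtain exact samplers for Latin transversals, within a constant factor of the Erd\H os--Spencer existence condition \cite{ES91}, and for $r\times q$ Latin rectangles with $r\le q/500$. The exact sampler of McKay and Wormald \cite{MW91} needs $r=o(q^{1/3})$. Precise statements are in Section~\ref{sec:app}.

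\section{Technical overview}

\subsection{Insertion through a signed expansion}
As in \cite{WY24,LWYZZ26}, we insert the constraints one at a time and maintain a uniform solution of those inserted so far. If the current solution violates the new constraint, it must be turned back into a uniform solution of the old ones. We write the measure of violating solutions as a signed sum of copies of the old measure, up to local changes. The sum is organized as a tree, and a walk on the tree cancels the negative terms, in the manner of the Garsia--Milne involution principle \cite{GM81}.

This outline is not new. The exact sampler of \cite{LWYZZ26} also realizes a signed identity and then retries. Signed flows appear in \cite{Ach26,JMP26}, and our analysis of the walk is the absorption argument of \cite{Ach26}. Those works use an expansion over $2$-trees, which relies on independence. Our contribution is a different expansion, based on the following two ideas.

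\subsection{Releasing a pinned cell}
In a product space, a fixed value can be forgotten once no constraint involves its variable. In a permutation, fixing a cell $(x,y)$ changes the probability of every other cell. We undo the pin by exchanging $y$ with a random column $y'$. This transposition is familiar from \cite{ES91,LS07,HS17}. If no remaining constraint meets $x$ or $y$, the exchange is an exact bijection except for the constraints that meet the single column $y'$. The interaction of a pin with its whole permutation is therefore captured by correction terms of total weight $O(dp)$, whatever the size of the permutation.

\subsection{Light and heavy constraints}
Fixing the cells of a violated constraint makes other constraints more likely to be violated. A constraint whose conditional probability is at most $\theta\approx\sqrt p$ is removed by inclusion--exclusion, at a price equal to that probability. The others are \emph{heavy}. Treating nearly violated constraints separately goes back to Beck \cite{Bec91}. We reveal the rows of a heavy constraint one at a time until it is satisfied. This takes $O(1)$ steps on average, each at a price of $O(dp)$.

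A violation of probability $p$ raises the log-probabilities of all other constraints by at most $2d\ln(1/p)$ in total (Lemma~\ref{lem:gain}). It therefore creates only $O(d)$ heavy constraints, although it may have $2kd$ neighbours. The total price is about $d\theta+d^2p$, which is small when $pd^2$ is small.

\section{Preliminaries}

\subsection{Notations}
Running times are in the unit-cost model. An arithmetic operation on rationals, a uniform choice from a range of integers, and a coin of rational bias each take one step. We write $A+a$ and $A-a$ for adding and removing one element of a set, and $(f)_j=f(f-1)\cdots(f-j+1)$.

A \emph{pinning} $\sigma$ is a set of cells with no two in one line. Lines that $\sigma$ does not meet are \emph{free}. We write $\PP[\,\cdot\mid\sigma]$ for conditioning on $\sigma\subseteq X$, and $p(C\mid\sigma)=\PP[C\subseteq X\mid\sigma]$. This is $0$ unless $\sigma\cup C$ is a pinning. In that case, if permutation $i$ has $f_i$ free rows and contains $j_i$ cells of $C\setminus\sigma$, then
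\begin{equation}\label{eq:cond}
p(C\mid\sigma)=\prod_i 1/(f_i)_{j_i}.
\end{equation}

When $p(C\mid\sigma)>0$, we form the pinning $\sigma\oplus C$ by adding the cells of $C\setminus\sigma$ in a fixed order, skipping any cell whose row is at that moment the last free row of its permutation. A skipped cell is forced, so $\sigma\oplus C\subseteq X$ if and only if $\sigma\cup C\subseteq X$.

\subsection{Inequalities}
For $0\le x\le0.1$ we have
\begin{equation}\label{eq:log}
-\ln(1-x)\le1.1x\qquad\text{and}\qquad\ln(1+x)\ge0.9x .
\end{equation}

\begin{lemma}\label{lem:far}
Suppose that $C$ meets no line of $\sigma$. Let $C$ and $\sigma$ have $k_i$ and $s_i$ cells in permutation $i$, and put $\chi=\sum_ik_is_i/q_i$. If $\chi<1$, then $p(C\mid\sigma)\le p_C/(1-\chi)$.
\end{lemma}
\begin{proof}
By \eqref{eq:cond}, $p_C/p(C\mid\sigma)=\prod_i(q_i-s_i)_{k_i}/(q_i)_{k_i}$. This is the probability under $\PP$ that no row of $C$ is sent to a column of $\sigma$. By the union bound it is at least $1-\chi$.
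\end{proof}

\begin{lemma}\label{lem:gain}
Let $r=p(C\mid\sigma)>0$ and $\sigma'=\sigma\oplus C$. Then $|\sigma'\setminus\sigma|\le\log_2(1/r)$, and
\[
\sum_{E\in\cC:\ p(E\mid\sigma')>0}\ln\frac{p(E\mid\sigma')}{p(E\mid\sigma)}\le2d\ln\frac1r ,
\]
where every term is nonnegative.
\end{lemma}
\begin{proof}
Each new cell is added to a permutation that has some number $f\ge2$ of free rows, and the product of these numbers is $1/r$. This proves the first claim. For the second, it suffices to show that one addition contributes at most $2d\ln f$.

Let $E$ have positive probability after the addition. If $E$ contains the new cell, its probability is multiplied by $f$, and there are at most $d$ such constraints. Otherwise, let $E$ meet $j\le f-1$ of the remaining free rows of this permutation. Its probability is multiplied by $(f)_j/(f-1)_j=f/(f-j)\ge1$. By convexity in $j$,
\[
\ln\frac f{f-j}\le\frac j{f-1}\ln f .
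\]
The values of $j$ sum to at most $d(f-1)$ over all $E$, so these constraints also contribute at most $d\ln f$.
\end{proof}

\section{Signed expansion}\label{sec:exp}

Fix a satisfiable set $\cA\subseteq\cC$ and a constraint $C^*\in\cC\setminus\cA$ to be inserted. Let $\mu_\cA$ be the uniform distribution on the valid assignments that satisfy $\cA$.

\subsection{States and moves}
A \emph{state} is a pair $s=(\sigma,D)$, where $\sigma$ is a pinning and $D\subseteq\cA$ is a set of \emph{dropped} constraints. The constraints in $\cA\setminus D$ are \emph{active}. Define
\[
\nu_s(X)=\PP[X\mid\sigma]\cdot\mathbf 1[X\text{ satisfies all active constraints}],\qquad z(s)=\sum_X\nu_s(X)\le1 .
\]
Put $z_0=z(\emptyset,\emptyset)>0$, so that $\nu_{\emptyset,\emptyset}=z_0\mu_\cA$.

\begin{definition}[moves]
A move at $(\sigma,D)$ produces child states with real coefficients. Children with coefficient $0$ are omitted. A \emph{main} child always has coefficient $1$.
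\begin{itemize}
\item $\Drop(C)$, for active $C$. The main child is $(\sigma,D+C)$. The \emph{violation} child is $(\sigma\oplus C,D+C)$, with coefficient $-p(C\mid\sigma)$.
\item $\Restore(C)$, for $\sigma=\emptyset$ and $C\in D$. The main child is $(\emptyset,D-C)$. The violation child is $(\emptyset\oplus C,D)$, with coefficient $+p_C$.
\item $\Reveal(x)$, for a free row $x$. For each of the $f$ free columns $y$ of its permutation there is a child $(\sigma+(x,y),D)$, with coefficient $1/f$.
\item $\Release(x,y)$, for a cell $(x,y)\in\sigma$ such that no active constraint meets row $x$ or column $y$. The main child is $(\sigma-(x,y),D)$. Let $F$ consist of $y$ and the free columns of its permutation, and let $f=|F|$. For each $y'\in F$, list the active constraints that meet $y'$ as $E_1,\dots,E_t$. For each $j\le t$ there is a violation child, labelled $(y',j)$, with state $(\sigma\oplus E_j,\,D\cup\{E_j,\dots,E_t\})$ and coefficient $-p(E_j\mid\sigma)/f$.
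\end{itemize}
\end{definition}

The \emph{left ports} of a move at $s$ are the parent and the children with negative coefficient. The \emph{right ports} are the children with positive coefficient. The parent port carries the measure $\nu_s$, and a child with state $s'$ and coefficient $c$ carries $|c|\nu_{s'}$. Each side thus carries a measure on pairs (port, assignment).

\begin{lemma}\label{lem:route}
Every move has a randomized \emph{forward rule} that maps the left measure to the right measure, and a \emph{backward rule} that maps the right measure to the left measure. The rules take time $O(kd)$ for $\Release$ and $O(k)$ for the other moves. In particular, if the children have states $s_j$ and coefficients $c_j$, then $z(s)=\sum_jc_jz(s_j)$.
\end{lemma}
\begin{proof}
For the first three moves, the definitions give
\begin{gather*}
\nu_{\sigma,D}+p(C\mid\sigma)\,\nu_{\sigma\oplus C,D+C}=\nu_{\sigma,D+C},\\
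\nu_{\emptyset,D}=\nu_{\emptyset,D-C}+p_C\,\nu_{\emptyset\oplus C,D},\qquad
\nu_{\sigma,D}=\sum_y\tfrac1f\,\nu_{\sigma+(x,y),D}.
\end{gather*}
In each identity, the measures on one side have disjoint supports, which are told apart by testing $C\subseteq X$ or by reading $X(x)$. Both rules keep $X$ and pass it to the port on the other side whose support contains it.

Now consider $\Release(x,y)$, and put $\sigma^-=\sigma-(x,y)$. For $X\supseteq\sigma$ and $y'\in F$, let $X'$ be obtained from $X$ by exchanging the columns $y$ and $y'$. The map $(X,y')\mapsto X'$ is a bijection onto the valid assignments that contain $\sigma^-$, and $y'=X'(x)$. Moreover, $\PP[X'\mid\sigma^-]=\PP[X\mid\sigma]/f$.

Active constraints avoid row $x$ and column $y$. One that meets $y'$ is satisfied by $X'$, because $(x,y')\in X'$. Any other has the same status under $X$ and $X'$. So the right measure corresponds to the pairs $(X,y')$ in which $X$ satisfies all active constraints that avoid $y'$, each with mass $\PP[X\mid\sigma]/f$. We split these pairs as follows.
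\begin{itemize}
\item If $X$ satisfies all of $E_1,\dots,E_t$, assign the pair to the parent port. Summing over $y'\in F$ gives $\nu_{\sigma,D}$.
\item If $E_j$ is the first of them that $X$ violates, assign the pair to the port $(y',j)$. Its mass is $p(E_j\mid\sigma)\PP[X\mid\sigma\oplus E_j]/f$, so we obtain exactly the measure of that port.
\end{itemize}
The forward rule takes $y'$ uniformly from $F$ at the parent port, and from the label at a child port, and then performs the exchange. The backward rule reads $y'$, undoes the exchange, and finds the port by testing $E_1,\dots,E_t$. We store $X$ together with its inverse, so an exchange takes constant time.
\end{proof}

\subsection{Expansion trees}
A \emph{strategy} grows a possibly infinite tree from a root with state $(\emptyset\oplus C^*,\emptyset)$. At each node it selects a move, which may depend on the path from the root. It may instead stop, in two cases only. A node with state $(\emptyset,\emptyset)$ may be declared a \emph{leaf}, and a node whose measure is zero may be declared \emph{dead}. We write $\nu_u$ and $z(u)$ for the quantities of the state at $u$.

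Let $\omega(u)$ be $p_{C^*}$ times the product of the coefficients on the path to $u$, and let $w(u)=|\omega(u)|$. A node is \emph{positive} or \emph{negative} according to the sign of $\omega(u)$.

A \emph{guide} gives the children of each node probabilities that sum to at most $1$; with the remaining probability it aborts. Let $\pi(u)$ be the probability that the guide, started at the root, reaches $u$.

The tree is never built in full. We store the current node together with a log of changes, so that a step down can be undone in the time it took. The \emph{cost} $t(u)\ge1$ is the number of operations needed to enter $u$ and select its move, plus an allowance for one step of the guide and one application of a rule at $u$. Let $W(u)$ be the total cost of the path from the root to $u$, both ends included.

\begin{condition}\label{cond}
The strategy, the guide and the numbers $0<\alpha\le1/2$ and $0<\delta<1$ satisfy
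\[
w(u)\le\alpha\,\pi(u)\,(1-\delta)^{W(u)}\qquad\text{for every node }u.
\]
\end{condition}

Below, $\ell$ ranges over leaves, and $\ell\succeq u$ means that $\ell$ is $u$ or a descendant of $u$.

\begin{lemma}\label{lem:sum}
Under Condition~\ref{cond}, we have $\sum_\ell w(\ell)\le\alpha$ and $\sum_\ell w(\ell)W(\ell)\le\alpha/\delta$. For every node $u$,
\begin{equation}\label{eq:sum}
\omega(u)z(u)=z_0\sum_{\ell\succeq u}\omega(\ell).
\end{equation}
In particular, $\mu_\cA[C^*\subseteq X]=\sum_\ell\omega(\ell)\le\alpha$.
\end{lemma}
\begin{proof}
The two bounds follow from $\sum_\ell\pi(\ell)\le1$ and $W(1-\delta)^W\le1/\delta$. For \eqref{eq:sum}, apply Lemma~\ref{lem:route} repeatedly down to depth $h$. Since $z\le1$, the nodes at depth $h$ contribute at most $\alpha(1-\delta)^h$ in absolute value, which tends to $0$. The last claim is \eqref{eq:sum} at the root, because
\begin{equation}\label{eq:root}
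w(\mathrm{root})\,\nu_{\mathrm{root}}(X)=z_0\,\mu_\cA(X)\,\mathbf 1[C^*\subseteq X].\qedhere
\end{equation}
\end{proof}

\section{Sampling algorithm with signed expansion}

In this section we assume Condition~\ref{cond}.

\subsection{The algorithm}
The subroutine $\Draw$ follows the guide from the root. After each unit of cost it gives up with probability $\delta$. It also gives up if the guide aborts or reaches a dead node. On reaching a leaf $\ell$, it returns $\ell$ with probability
\[
\frac{w(\ell)}{\alpha\,\pi(\ell)(1-\delta)^{W(\ell)}}\le1,
\]
and otherwise gives up. Thus $\Draw$ returns each leaf $\ell$ with probability $w(\ell)/\alpha$, and takes expected time $O(1/\delta)$.

Attach an extra edge above the root. A \emph{token} $(u,X)$ is an assignment $X$ placed on the edge above $u$. It travels down if $u$ is positive and up if $u$ is negative. At a node with a move, the incident edges are the ports of that move. At a positive node tokens arrive through left ports and leave through right ports, and we apply the forward rule. At a negative node the directions are reversed, and we apply the backward rule. This defines the \emph{walk}, which stops on arriving at a positive leaf.

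\begin{algorithm}
\caption{$\Insert(X,C^*)$}
\KwIn{an assignment $X\sim\mu_\cA$.}
\KwOut{an assignment with law $\mu_{\cA+C^*}$.}
\While{true}{
  toss a coin that shows heads with probability $1/(1+\alpha)$\;
  \eIf{heads}{
     \lIf{$X$ satisfies $C^*$}{\Return $X$}
     run the walk from $(\mathrm{root},X)$ and let $X$ be its final assignment\;
  }{
     call $\Draw$\;
     \If{it returns a negative leaf $\ell$}{
        run the walk from $(\ell,X)$ and let $X$ be its final assignment\;
     }
  }
  undo the log\;
}
\end{algorithm}

\subsection{Correctness and running time}
\begin{lemma}\label{lem:insert}
The set $\cA+C^*$ is satisfiable. If $X\sim\mu_\cA$, then $\Insert$ returns an assignment with law $\mu_{\cA+C^*}$ in expected time $O(k+\alpha/\delta)$.
\end{lemma}
\begin{proof}
Satisfiability follows from Lemma~\ref{lem:sum}. Define a measure on tokens by $M(u,X)=w(u)\nu_u(X)/z_0$. By \eqref{eq:sum}, the edge above $u$ has mass at most $\sum_{\ell\succeq u}w(\ell)$. Hence the total mass of $M$ is at most $\sum_\ell w(\ell)W(\ell)<\infty$.

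Let $M_0$ be the restriction of $M$ to the edges above the root and the negative leaves, and let $M_1$ be its restriction to the edges above the positive leaves. By \eqref{eq:sum} at the root, $M_0$ and $M_1$ have the same mass. Consider one iteration that starts with $X\sim\mu_\cA$. By \eqref{eq:root} and the law of $\Draw$, it starts a walk according to the measure $M_0/(1+\alpha)$.

Let $K$ be the transition kernel of the walk, set to zero on the edges above positive leaves. Every edge of positive mass outside the support of $M_0$ is fed by exactly one node. At that node, Lemma~\ref{lem:route} maps the incoming part of $M$ to the outgoing part. Therefore $M=M_0+MK$. Iterating this identity gives
\begin{equation}\label{eq:occ}
\sum_{t\ge0}M_0K^t\le M .
\end{equation}
Since $M$ is finite, the walk stops almost surely. Started from $M_0$, its stopping measure is at most $M_1$ and has the same mass as $M_1$, so it equals $M_1$. At a leaf $\ell$ we have $M_1(\ell,\cdot)=w(\ell)\mu_\cA$. Thus, given that a walk is run, its final assignment has law $\mu_\cA$.

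If the coin shows tails and no walk is run, then $X$ has not been inspected and still has law $\mu_\cA$. So, given that an iteration does not return, the next one starts with $X\sim\mu_\cA$. Given that it returns, its output has law $\mu_{\cA+C^*}$. It returns with probability at least $(1-\alpha)/(1+\alpha)\ge1/3$.

It remains to bound the time of one iteration. Testing $C^*$ takes time $O(k)$, and $\Draw$ contributes $O(\alpha/\delta)$ in expectation. By \eqref{eq:occ}, the edge above $u$ is traversed at most $\sum_{\ell\succeq u}w(\ell)$ times in expectation. Each application of a rule at $u$ uses an edge below $u$, so the same bound holds for the number of applications. The walk therefore takes expected time of order
\[
\sum_ut(u)\sum_{\ell\succeq u}w(\ell)=\sum_\ell w(\ell)W(\ell)\le\alpha/\delta .
\]
Undoing the log takes no longer than writing it.
\end{proof}

\begin{proposition}\label{prop:frame}
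Let $\cC=\{C_1,\dots,C_m\}$. Suppose that, for each $j$, inserting $C_j$ into $\{C_1,\dots,C_{j-1}\}$ satisfies Condition~\ref{cond} with parameters $\alpha_j$ and $\delta$. Put $T=\sum_j(k+\alpha_j/\delta)$. Then $\Phi$ is satisfiable. After preprocessing in time $O(n+km)$, one can sample exactly in expected time $O(n+T)$ and count approximately in expected time $O\bigl(n+T+T\varepsilon^{-2}\sum_j\alpha_j\bigr)$.
\end{proposition}
\begin{proof}
To sample, draw $X\sim\PP$ and apply Lemma~\ref{lem:insert} $m$ times.

The number of solutions is $\prod_iq_i!\prod_j\rho_j$, where $\rho_j\ge1/2$ is the probability that a uniform solution of the first $j-1$ constraints satisfies $C_j$. To estimate $\rho_j$, call $\Draw$ with probability $\alpha_j$. Let $Y$ be the sign of the leaf returned, or $0$ if there is none. By Lemma~\ref{lem:sum}, $\mathbb E Y=1-\rho_j$ and $\mathbb EY^2\le\alpha_j$.

Let $\hat\rho_j$ be the average of $R=\lceil40\varepsilon^{-2}\sum_j\alpha_j\rceil$ independent copies of $1-Y$. The product $\prod_j\hat\rho_j$ is unbiased, and its relative variance is at most
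\[
\prod_j(1+4\alpha_j/R)-1\le\e^{\varepsilon^2/10}-1\le\varepsilon^2/4 .
\]
Chebyshev's inequality completes the proof.
\end{proof}

\section{Analysis for general PDC formulas}\label{sec:general}

We now prove Theorem~\ref{thm:main}. Only the upper bound $p_C\le p$ is used, so we may increase $p$ and assume
\[
\theta=\frac1{100d},\qquad p=\theta^2,\qquad\text{so that}\qquad dp=\frac{\theta}{100}.
\]
Put $\Lambda=\ln(1/\theta)\ge\ln100$.

\subsection{The strategy}
By a \emph{violation} we mean a step to a violation child, or the initial step that pins $C^*$. It replaces $\sigma$ by $\sigma\oplus C$ for some $C$, and its \emph{probability} is $p(C\mid\sigma)$.

Every active constraint is \emph{quiet}, \emph{waiting} or \emph{heavy}. Waiting constraints are kept in a queue and heavy ones in a list. To \emph{wake} a quiet constraint is to append it to the queue. A quiet constraint has a counter. Before the root is entered, all constraints are quiet with counter $0$. A constraint also becomes quiet with counter $0$ when it leaves $D$.

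Each permutation has a pointer that runs cyclically through its rows. To \emph{open} a row $x$, we do two things:
\begin{enumerate}[(i)]
\item wake all quiet constraints that meet $x$;
\item advance the pointer of its permutation $4k$ times. At each row visited, add $1$ to the counter of every quiet constraint that meets this row, and wake any whose counter reaches $k$.
\end{enumerate}
The counters detect constraints whose probability may have doubled because their permutations have lost many rows.

On entering a node, we update $D$ and $\sigma$. For each newly pinned cell $(x,y)$, we wake all quiet constraints that meet $y$. If the cell was pinned by a violation, we also open $x$. We then apply the first applicable rule below, repeating until a move is selected or the strategy stops.
\begin{enumerate}[(R1)]
\item If the queue is nonempty, remove its first constraint $C$. If $p(C\mid\sigma)\le\theta$, select $\Drop(C)$. Otherwise append $C$ to the heavy list.
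\item If the heavy list is nonempty, call its first constraint $C$ the \emph{target}. If $p(C\mid\sigma)=0$, remove it and select $\Drop(C)$. If $p(C\mid\sigma)=1$, declare the node dead. Otherwise let $(x,y^*)$ be the first cell of $C\setminus\sigma$ whose permutation has at least two free rows; it exists by \eqref{eq:cond}. If $x$ has not been opened since $\sigma$ last changed, open it. If it has, select $\Reveal(x)$.
\item If $\sigma\ne\emptyset$, select $\Release$ for the most recently pinned cell of $\sigma$.
\item If $D\neq\emptyset$, select $\Restore$ for the most recently dropped member of $D$.
\item Declare the node a leaf.
\end{enumerate}
A step from $\Reveal(x)$ is a \emph{hit} if it pins $(x,y^*)$, and a \emph{miss} otherwise.

\begin{lemma}\label{lem:quiet}
Whenever a rule is applied, every quiet constraint $C$ meets no line of $\sigma$ and has $p(C\mid\sigma)\le2p$.
\end{lemma}
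\begin{proof}
The constraint $C$ has been quiet since a moment at which $\sigma$ was empty and its counter was $0$. Every cell now in $\sigma$ was pinned after that moment, and its row was opened after that moment. For a revealed cell this holds because no $\Restore$ occurs between the opening and the $\Reveal$. Hence $C$ meets neither line of the cell.

If $\sigma$ has $s_i$ cells in permutation $i$, the pointer of this permutation has since advanced at least $4ks_i$ times. It has therefore visited each row more than $4ks_i/q_i-1$ times. With $\chi$ as in Lemma~\ref{lem:far}, the counter of $C$ exceeds $4k\chi-k$. The counter is less than $k$, so $\chi<1/2$, and Lemma~\ref{lem:far} applies.
\end{proof}

In (R3) all active constraints are quiet, so $\Release$ is a legal move. The lemma also shows that every violation has probability at most $\theta$: the bound is $\theta$ for $\Drop$, $2p$ for $\Release$, and $p$ for $\Restore$ and the root.

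\subsection{Counting events along a path}
Fix a node $u$, and consider the path to $u$, including the work done at $u$. Let it contain $V$ violations, with probabilities $r_1,\dots,r_V$, and put
\[
U=\frac1\Lambda\sum_{j=1}^V\ln\frac1{r_j}\ \ge\ V .
\]
Let $N$ be the number of openings, $S$ the number of hits, and $H$ the number of times a constraint becomes heavy. Each pin has its own opening, and each violation pins at least one cell. So $V$ and the number of pins are both at most $N$.

An \emph{episode} of a constraint $C$ starts when $C$ is woken and ends when it leaves the queue. Its \emph{gain} $g$ is the sum of $\ln\bigl(p(C\mid\sigma')/p(C\mid\sigma)\bigr)$ over the violations $\sigma\to\sigma'$ during the episode. We include the violation that woke $C$, if there is one, and omit terms with $p(C\mid\sigma')=0$.

\begin{lemma}\label{lem:episode}
Let $G=\ln(\theta/2p)$. At the end of an episode with gain $g$, we have $p(C\mid\sigma)\le2p\e^g$. Summing over all episodes, $\sum g/G\le3dU$.
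\end{lemma}
\begin{proof}
While $C$ is waiting, only $\Drop$ moves are made, so $\sigma$ changes only through violations. Suppose that $C$ was woken by a violation or by an opening in (R2). Just before that it had probability at most $2p$ by Lemma~\ref{lem:quiet}, and the bound follows.

Otherwise $C$ was woken by the column of a revealed cell $(x,y)$. It was still quiet after $x$ had been opened, so it does not meet $x$. Thus $p(C\mid\sigma)=0$ throughout the episode.

The episodes of one constraint do not overlap, so Lemma~\ref{lem:gain} gives $\sum g\le2d\Lambda U$. Finally, $G=\Lambda-\ln2\ge2\Lambda/3$.
\end{proof}

\begin{lemma}\label{lem:count}
The following hold, where $c_1\ge1$ is an absolute constant.
\begin{enumerate}[(a)]
\item $H\le3dU$, and there are at most $H$ misses.
\item $N\le S+(1.5\Lambda+3d+1)U$.
\item There are at most $6dN$ episodes, and at most $7dN$ additions to $D$.
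\item $W(u)\le c_1kdN$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By Lemma~\ref{lem:episode}, an episode that makes its constraint heavy has $g>G$, so there are at most $3dU$ such episodes. A miss reduces the probability of the target to $0$. The pinning only grows while the heavy list is nonempty, so this target is dropped before any further $\Reveal$.

(b) By Lemma~\ref{lem:gain}, violations open at most $\sum_j\log_2(1/r_j)\le1.5\Lambda U$ rows. Between consecutive changes of $\sigma$, rule (R2) opens at most one row. The next change after such an opening, if there is one, is a hit, a miss, or a violation other than the first. So (R2) opens at most $S+H+V$ rows.

(c) Step (i) wakes at most $dN$ constraints in total, and so do the pinned columns. Step (ii) makes at most $4kdN$ increments, so it wakes at most $4dN$ constraints. Every $\Drop$ concerns a constraint that was woken. A violation child of $\Release$ adds at most $d$ further constraints to $D$, and $V\le N$.

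(d) We maintain the list of constraints on each line and an array of the free columns of each permutation. By \eqref{eq:cond}, computing $p(C\mid\sigma)$ takes time $O(k)$. An opening, a pin or a $\Release$ costs $O(kd)$. There are $O(N)$ of these, since each $\Release$ before $u$ removes a pin or leads to a violation. Every other move or application of a rule costs $O(k)$. There are $O(dN)$ of these by (c), since each $\Restore$ before $u$ removes a member of $D$ or leads to a violation. The steps of the guide defined below take constant time beyond these bounds.
\end{proof}

\subsection{The guide}
The guide makes violations and hits somewhat more likely than their coefficients indicate.
\begin{itemize}
\item At $\Drop(C)$ with $r=p(C\mid\sigma)>0$, take the violation child with probability $3\max(r,p)$, and otherwise the main child. If $r=0$, take the main child.
\item At $\Restore$, take the violation child with probability $3p$, and otherwise the main child.
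\item At $\Release$, take the main child with probability $1-6dp$. Otherwise choose $y'\in F$ and $j\in\{1,\dots,d\}$ uniformly. Take the child $(y',j)$ if it exists, and abort if not.
\item At $\Reveal(x)$, take the column $y^*$ with probability $\theta$, and otherwise a uniform free column.
\end{itemize}

\begin{lemma}\label{lem:main}
Condition~\ref{cond} holds with $\alpha=3p$ and $\delta=p/(c_1k)$.
\end{lemma}
\begin{proof}
The ratio $w(u)/(\alpha\pi(u))$ is a product. The root contributes $p_{C^*}/(3p)$, and each later step contributes the absolute value of its coefficient divided by its probability under the guide.

\emph{Violations.} A violation of probability $r$ contributes at most $\frac13\min(1,r/p)$. For $\Release$, the factor is $r/(6p)$ and we use $r\le2p$. Since $p=\e^{-2\Lambda}$,
\[
\tfrac13\min(1,r/p)\le\e^{-1}(r/p)^{1/(2\Lambda)}=\exp\Bigl(-\frac{\ln(1/r)}{2\Lambda}\Bigr).
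\]
Together the violations contribute at most $\e^{-U/2}$.

\emph{Hits and misses.} If the permutation has $f\ge2$ free rows, a hit contributes $1/(1+\theta(f-1))\le1/(1+\theta)$. A miss contributes $1/(1-\theta)$.

\emph{Main children.} A main child taken with probability $1-\beta$ contributes $1/(1-\beta)$, and always $\beta\le0.03$. Let $B$ be the sum of these numbers $\beta$. A $\Drop$ with $r>0$ ends an episode, of gain $g$ say. By Lemma~\ref{lem:episode} and the convexity of $\e^g$ on $[0,G]$,
\[
\max(r,p)\le\min(\theta,2p\e^g)\le2p+\theta g/G .
\]
There are at most $7dN$ steps to the main child of a $\Restore$, and at most $N$ to the main child of a $\Release$. By Lemmas~\ref{lem:episode} and~\ref{lem:count},
\[
B\le3\,(2p\cdot6dN+\theta\cdot3dU)+3p\cdot7dN+6dp\cdot N=0.63\,\theta N+0.09\,U .
\]

We also have $\delta W(u)\le dpN=0.01\,\theta N$. Combining these bounds with \eqref{eq:log} gives
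\[
\ln\frac{w(u)}{\alpha\pi(u)(1-\delta)^{W(u)}}\le-\frac U2-0.9\,\theta S+1.1\,\bigl(\theta H+0.64\,\theta N+0.09\,U\bigr).
\]
Since $\theta\le0.01$, we have $1.5\,\theta\Lambda\le0.07$. Lemma~\ref{lem:count} then gives $\theta H\le0.03\,U$ and $\theta N\le\theta S+0.11\,U$. The right-hand side is therefore at most
\[
(-0.9+0.704)\,\theta S+(-0.5+0.033+0.078+0.099)\,U\le0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every subset of $\cC$ obeys the same upper bounds $p$, $d$ and $k$, so Lemma~\ref{lem:main} applies to every insertion. We have $\alpha/\delta=3c_1k$. Hence Proposition~\ref{prop:frame} applies with $T=O(km)$ and $\sum_j\alpha_j=3pm$. The counting bound follows from $pm^2\le pd^2n^2\le n^2$.
\end{proof}

\section{Analysis for formulas of width two}

We now prove Theorem~\ref{thm:two}. Put $\lambda=3b/q\le0.006$. For any line, say of permutation $i$,
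\begin{equation}\label{eq:load}
\sum_{C\text{ meets the line}}p_C\le\frac b{q_i}+\frac{q_ib}{q_i(q-1)}\le\lambda .
\end{equation}

\subsection{The strategy}
There are now no heavy constraints, counters or pointers. Whenever a cell is pinned, we wake all quiet constraints that meet its row or its column. So a quiet constraint meets no line of $\sigma$. The rules, in order of priority, are as follows.
\begin{enumerate}[(T1)]
\item If the latest violation pinned a cell of permutation $i$ and left it with fewer than $q_i/2$ free rows, reveal its free rows one after another until none is left. This permutation is then \emph{exhausted} until $\sigma$ is next empty.
\item If the queue is nonempty, remove its first constraint $C$. Declare the node dead if $p(C\mid\sigma)=1$, and otherwise select $\Drop(C)$.
\item Otherwise apply (R3)--(R5).
\end{enumerate}

All active constraints that meet a newly exhausted permutation are waiting, so they are dropped before the next $\Release$. None is restored until $\sigma$ is empty. Thus, while a permutation is exhausted, either it has no free row or no active constraint meets it. In particular, no cell is pinned in it during this time. Whenever (T2) or (T3) is applied, every other permutation has at least $q_i/2$ free rows.

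\begin{lemma}\label{lem:twocount}
Consider a path with $V$ violations.
\begin{enumerate}[(a)]
\item At most $4V$ cells are pinned along it.
\item At most $4bV$ of its $\Drop$ moves have $p(C\mid\sigma)>0$, and these have $p(C\mid\sigma)\le2/q$.
\item At a $\Release$, every active constraint $E$ has $p(E\mid\sigma)\le5p_E$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Violations pin at most $2V$ cells. Exhausting permutation $i$ takes fewer than $q_i/2$ reveals. It is preceded by more than $q_i/2$ pins made there by violations since $\sigma$ was last empty, and it happens at most once in each such period.

(b) The constraint $C$ was woken by a cell that is still pinned. Since $p(C\mid\sigma)>0$, it contains that cell. Since $p(C\mid\sigma)<1$, it has a second cell, in a free row. The permutation of that row is not exhausted, so $p(C\mid\sigma)\le2/q$. Each pin wakes at most $b$ such constraints.

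(c) The constraint $E$ is quiet and meets no exhausted permutation. By \eqref{eq:cond}, $p(E\mid\sigma)/p_E\le4(q-1)/(q-2)\le5$.
\end{proof}

\subsection{The guide}
At $\Drop(C)$ and $\Restore(C)$, the guide takes the violation child with probability $3p(C\mid\sigma)$, and otherwise the main child. At $\Reveal$ it takes a uniform child. At $\Release$ it takes the main child with probability $1-15\lambda$. Otherwise it chooses $y'\in F$ uniformly, takes each child $(y',j)$ with probability $p(E_j\mid\sigma)/(5\lambda)$, and aborts with the remaining probability. This is well defined by \eqref{eq:load} and Lemma~\ref{lem:twocount}(c).

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Take $\alpha=3p_{C^*}\le3\lambda$, and factor $w(u)/(\alpha\pi(u))$ as in Lemma~\ref{lem:main}. Each of the $V$ violations contributes exactly $1/3$, and each $\Reveal$ contributes $1$. A main child taken with probability $1-\beta$ contributes $1/(1-\beta)$, where $\beta\le15\lambda<0.1$. We bound the sum $B$ of these numbers $\beta$.
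\begin{itemize}
\item The $\Drop$ moves add at most $4bV\cdot6/q=8\lambda V$.
\item By \eqref{eq:load}, the additions of constraints $C$ to $D$ have total $p_C$ at most $2\lambda\cdot4V+\lambda V$. The first term accounts for woken constraints, and the second for violation children of $\Release$. So the $\Restore$ moves add at most $27\lambda V$.
\item The $\Release$ moves add at most $4V\cdot15\lambda=60\lambda V$.
\end{itemize}
Hence $B\le95\lambda V\le0.57V$.

Each pin or violation accounts for $O(d)$ work, so $W(u)\le c_2dV$ for an absolute constant $c_2\ge1$. With $\delta=1/(10c_2d)$, inequality \eqref{eq:log} gives
\[
\ln\frac{w(u)}{\alpha\pi(u)(1-\delta)^{W(u)}}\le-V\ln3+1.1\,(0.57+0.1)V<0 .
\]
So Condition~\ref{cond} holds for every insertion. Summing \eqref{eq:load} over the rows gives $\sum_j\alpha_j\le3\lambda n$. Proposition~\ref{prop:frame} now applies with $T=O(m+nd)=O(nd)$.
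\end{proof}

\section{Applications}\label{sec:app}

In each case below, an FPRAS follows as well.

\subsection{Satisfiability}
\begin{corollary}
Consider a CNF formula with $n$ variables and $m$ clauses, each containing $k$ distinct variables. If every variable occurs in at most $2^{k/2}/100$ clauses, a uniform solution can be generated in expected time $O(n+km)$.
\end{corollary}
\begin{proof}
Give each variable its own permutation of size two, with one unused row. Boolean assignments correspond bijectively to valid assignments. We have $p=2^{-k}$, and the line degree is the largest number of occurrences of a variable. Apply Theorem~\ref{thm:main}.
\end{proof}

\subsection{Restricted positions and Latin structures}
\begin{corollary}
Each of the following can be generated exactly uniformly.
\begin{enumerate}[(a)]
\item A permutation that avoids the zeros of a $q\times q$ matrix with at most $b$ zeros in each line, where $1\le b\le q/500$. Given the list of zeros, the expected time is $O(qb)$.
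\item A Latin transversal of a $q\times q$ array in which no symbol appears more than $q/500$ times, in expected time $O(q^3)$.
\item An $r\times q$ Latin rectangle with $2\le r\le q/500$, in expected time $O(r^2q^2)$.
\end{enumerate}
\end{corollary}
\begin{proof}
We apply Theorem~\ref{thm:two}. In (a), each zero is a constraint of width one, and $d\le b$. In (b), forbid each pair of cells that have equal symbols and lie in different lines. Then $b=\lfloor q/500\rfloor$ is admissible, and $d\le qb$. In (c), use $r$ permutations of size $q$, and forbid any two of them to use the same cell. Then $b=r-1$, $d=q(r-1)$ and $n=rq$.
\end{proof}

\subsection{Factors of independent transversals}
Let a $k$-uniform hypergraph have $n$ vertices and maximum degree $h\ge1$. Suppose that its vertices are split into parts of size $q$, and that each edge has at most one vertex in each part. A \emph{factor of independent transversals} is a partition of the vertices into $q$ sets, each containing one vertex of every part and no edge. In \cite{HQS24}, such factors are sampled approximately when $q$ is large, $k>32$ and $q^{k-32}\ge ck^{56}h^{32}$.

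\begin{corollary}
If $h\le q^{k/2-1}/100$, or if $k=2$ and $h\le q/500$, a uniform factor of independent transversals can be generated in expected time $O(qhn)$.
\end{corollary}
\begin{proof}
We use the encoding of \cite{HQS24}. Map each part bijectively to $\{1,\dots,q\}$, and for each edge and each value forbid all vertices of the edge to take that value. Each factor corresponds to exactly $q!$ solutions. Here $p=q^{-k}$, $d\le qh$ and $km\le qhn$, and each cell lies in at most $h$ constraints. Apply Theorem~\ref{thm:main} in the first case and Theorem~\ref{thm:two} in the second.
\end{proof}

\appendix
\section{Missing proof in Section 1}\label{app:hard}

For a graph $\Gamma$, let $Z_\Gamma(\gamma)=\sum_I\gamma^{|I|}$, where the sum is over independent sets. We use the following theorem \cite{SS14,GSV16}. Let $h\ge3$ and
\[
\gamma>\gamma_c(h)=\frac{(h-1)^{h-1}}{(h-2)^h}.
\]
Then there is no FPRAS for $Z_\Gamma(\gamma)$ on graphs of maximum degree $h$, unless $\mathbf{NP}=\mathbf{RP}$.

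\begin{proof}[Proof of Proposition~\ref{prop:hard}]
Put $a=q^{k/2}$, $h=4a$ and $\gamma=1/(a-1)$. Then
\[
\gamma_c(h)=\frac1{h-2}\Bigl(1+\frac1{h-2}\Bigr)^{h-1}\le\frac4{h-2}<\gamma .
\]
Let $\Gamma$ have maximum degree $h$. Give each vertex $k/2$ permutations of size $q$, each with one distinguished cell. Call the vertex \emph{occupied} if $X$ contains all its distinguished cells. Under $\PP$, vertices are occupied independently, each with probability $1/a$.

For each edge, add the constraint formed by the $k$ distinguished cells of its endpoints. The formula is $(k,q)$-uniform, with $p=q^{-k}$, $d\le h$ and $\Delta\le2h$. It is satisfied with probability $(1-1/a)^{|V(\Gamma)|}Z_\Gamma(\gamma)$. So an FPRAS for its solutions would give an FPRAS for $Z_\Gamma(\gamma)$.

The formulas of this form are closed under deleting constraints. In a uniform solution of any of them, a given vertex is occupied with probability at most $\gamma/(1+\gamma)\le1/2$. Thus adding one constraint keeps at least half of the solutions. A polynomial-time approximate sampler would estimate each of these ratios, and multiplying the estimates would give an FPRAS.
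\end{proof}

\end{document}
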